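# Periodicity and rationality of spectra and tilings on the real line, without boundedness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω ⊂ ℝ be any measurable set of measure one. We prove that every spectrum of Ω and every translational tiling by Ω is periodic and, after a translation, rational. This was known only for bounded sets. For tilings it answers a question of Kolountzakis and Lev. Periodicity follows from a sharp theorem: a partition of unity by translates of a nonnegative integrable function f is periodic whenever ‖f‖∞ > 1/2. As a result, Fuglede's conjecture on the line, in its original generality, reduces to finite cyclic groups. We also prove a spectral analogue of Tijdeman's dilation theorem and deduce new cases of the conjecture.

## 1. Introduction

Write $e(t)=\exp(2\pi it)$ and $\hat f(\xi)=\int f(x)e(-x\xi)\,dx$. Let $\Omega\subset\mathbb R$ have finite positive measure. A countable set $\Lambda$ is a *spectrum* of $\Omega$ if $\{e(\lambda x)\}_{\lambda\in\Lambda}$ is an orthogonal basis of $L^2(\Omega)$. It is a *tiling set* for $\Omega$ if $\sum_\lambda 1_\Omega(x-\lambda)=1$ almost everywhere.

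Fuglede [F] conjectured that a set of finite positive measure has a spectrum if and only if it tiles. Counterexamples are now known in all dimensions at least two (see [Z]), so only the line remains.

### Previous results

The structure theory on the line assumes boundedness throughout.

- Tilings by compactly supported functions were described by Leptin and Müller [LM] and by Kolountzakis and Lagarias [KLa]. Lagarias and Wang [LW] proved that tilings by bounded regions are periodic and rational.
- Iosevich and Kolountzakis [IK] proved that spectra of bounded sets are periodic.
- Fu and Song [FS] proved that these spectra are rational. By work of Dutkay and Lai [DL], this reduces the conjecture for *bounded* sets to cyclic groups.

Boundedness makes $\widehat{1_\Omega}$ analytic and its zero set discrete, and this information is lost for unbounded sets. Kolountzakis and Lev [KL1] constructed non-periodic tilings by positive integrable functions of unbounded support. They asked whether a set of finite measure can tile non-periodically ([KL1, §6], [KL2, §6.2]).

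### New results

**Theorem A.** *Let $\Omega\subset\mathbb R$ be measurable, with $|\Omega|=1$. Let $\Lambda\ni0$ be a spectrum of $\Omega$ or a tiling set for $\Omega$. Then $\Lambda+d=\Lambda$ for some positive integer $d$, and $\Lambda\subset\mathbb Q$.*

Both periodicity statements come from one theorem.

**Theorem B.** *Let $f\ge0$ and $\int f=1$, and suppose that $\sum_{\lambda\in\Lambda}f(x-\lambda)=1$ almost everywhere. If $\|f\|_\infty>1/2$, then $\Lambda$ is a union of $d$ cosets of $d\mathbb Z$ for some positive integer $d$.*

The constant $1/2$ cannot be lowered. For irrational $\theta\in(0,1)$, the function $(1+\theta)^{-1}1_{[0,1]}*1_{[0,\theta]}$ gives a partition of unity with the non-periodic set $\mathbb Z\cup(\theta\mathbb Z+\frac12)$. Its maximum $\theta/(1+\theta)$ tends to $1/2$ as $\theta\to1$. A dilation of the variable normalizes its integral.

Our next theorem restricts the primes needed in the denominators of a spectrum. A set $\Gamma\subset\mathbb R/\mathbb Z$ is a spectrum of a $d$-element set $A\subset\mathbb Z$ if $d^{-1/2}(e(a\gamma))_{a\in A,\gamma\in\Gamma}$ is unitary.

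**Theorem C.** *If $\Gamma$ is a spectrum of a finite set $A\subset\mathbb Z$, then so is $t\Gamma$ for every positive integer $t$ coprime to $2|A|$.*

This is a spectral analogue of Tijdeman's dilation theorem for tiles [T]. Tan and Zhang [TZ] showed how to remove such a prime when it divides the denominator exactly once. They used this to prove Fuglede's conjecture for cyclic groups of square-free order.

**Corollary D.**

1. *Every spectral set of finite measure in $\mathbb R$ tiles if and only if every spectral subset of every finite cyclic group tiles.*
2. *If every finite tile of $\mathbb Z$ satisfies the Coven–Meyerowitz condition (T2), then every tile of finite measure in $\mathbb R$ is spectral.*
3. *Let $d=2^ap^b$, with $p$ an odd prime and $a,b\ge0$. Every spectral set of $d$ integers tiles $\mathbb Z$. Every set of measure one in $\mathbb R$ that has a $d$-periodic spectrum tiles $\mathbb R$.*
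4. *Every spectral subset of $\mathbb Z_N$ tiles if $N=q^nR$, where $q$ is any prime and $R$ is odd, square-free and coprime to $q$.*

Proofs of the hypothesis in (2) have been announced by Li et al. and by Prajapati; see [T2] and the account in [SW]. With that result, (2) settles one direction of Fuglede's conjecture on the line in full generality. Part (3) covers all prime-power cardinalities and all cardinalities up to 14. Part (4) contains the square-free case [TZ].

Theorem B and the tiling case of Theorem A use only classical results. Rationality of spectra uses the finite rationality theorem of [FS]. Corollary D(3) also uses the preprint [SW]. We do not settle the spectral-to-tiling implication for general cyclic groups.

### Method

We first show that two tilings which stay close on a half-line must approach each other at the rate $\exp(-cn/\log n)$. Their difference has a spectral gap, and this rate is just fast enough for Levinson's uniqueness theorem to force equality. Compactness then gives periodicity.

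## 2. A one-sided uniqueness theorem

We use two classical results.

**Wiener's division lemma.** If $g,k\in L^1(\mathbb R)$ and $\operatorname{supp}\hat k$ is a compact subset of $\{\hat g\ne0\}$, then $k=h*g$ for some $h\in L^1(\mathbb R)$.

**Levinson's theorem** [Ko, Chapter VII]. Let $\rho$ be a finite complex measure on $\mathbb R$ such that
$$\int_1^\infty x^{-2}\log|\rho|([x,\infty))\,dx=-\infty .$$
If $\hat\rho$ vanishes on an interval, then $\rho=0$.

We also use this consequence of the Cauchy–Schwarz inequality:
$$\Big\|\sum_n|b_n|(1+|x-n|)^{-2}\Big\|_{L^2(dx)}\le C\|b\|_{\ell^2}.\tag{1}$$

**Proposition 1.** *Let $K$ be a compact subset of an open set $U\subset\mathbb R$, and let $M,\kappa>0$. For $n\in\mathbb Z$, let $\nu_n$ be a probability measure on $[n-M,n+M]$. Let $(c_n)$ be a bounded sequence. Assume that:*

*(a) $\sum_n c_n\,k*\nu_n=0$ whenever $\hat k\in C_c^\infty(U)$;*

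*(b) for every finitely supported sequence $(a_n)_{n\ge0}$,*
$$\int_K\Big|\sum_{n\ge0}a_n\hat\nu_n\Big|^2\ge\kappa\sum_{n\ge0}|a_n|^2 .$$

*Then $\sum_nc_n\nu_n=0$.*

By reflection, the same conclusion holds if (b) is assumed for $n\le0$ instead.

*Proof.* We use a commutator estimate with exponential weights, in the style of Combes–Thomas, and a product of sinc functions, in the style of Ingham.

Choose $r\in(0,1)$ with $K+[-3r,3r]\subset U$. Choose a Schwartz function $k_0$ whose Fourier transform equals $1$ on $K+[-r,r]$ and is supported in $K+[-2r,2r]$. Fix a large integer $N$ and put
$$\tau=\frac r{1+\log N}.$$
All constants $C$ below are independent of $N$.

*The kernel.* Define
$$k(t)=k_0(t)\prod_{j=1}^N\frac{\sin(3\tau t/j)}{3\tau t/j}.$$
The Fourier transform of the product of sinc functions is a probability measure. It is supported in $[-r,r]$, because $\frac{3\tau}{2\pi}\sum_{j\le N}1/j\le r$. Hence $\hat k\in C_c^\infty(U)$, and $\hat k=1$ on $K$.

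Each factor has modulus at most $1$, and those with $j\le\tau|t|$ have modulus at most $1/3$. So the product is bounded by $\exp(1-\tau\min(|t|,N))$. It follows that
$$|k*\nu_n(x)|\le C(1+|x-n|)^{-3}\exp\big(-\tau\min(|x-n|,N)\big).\tag{2}$$

*The weight.* Define
$$w(x)=\frac{\exp(\tau\varphi(x))}{1+\tau|x|},\qquad \varphi(x)=\min(\max(x,0),N).$$
Let $t=|x-n|$ and $s=\tau\min(t,N)$. Both $w(x)/w(n)$ and its reciprocal are at most $(1+\tau t)\exp(s)$. Since $\exp(s)-1\le s\exp(s)$, we get $|w(x)-w(n)|\le2\tau t\exp(s)\,w(n)$. Together with (2), this gives
$$|w(x)-w(n)|\,|k*\nu_n(x)|\le C\tau\,w(n)(1+|x-n|)^{-2}.\tag{3}$$

*Decay.* Put $b_n=w(n)c_n$, so that $b\in\ell^2(\mathbb Z)$. Let $b^+$ and $b^-$ be its restrictions to $n\ge0$ and $n<0$. By (a),
$$\sum_nb_n\,k*\nu_n(x)=\sum_n\big(w(n)-w(x)\big)c_n\,k*\nu_n(x).$$
By (1) and (3), the right side has $L^2$ norm at most $C\tau\|b\|_2$.

On the left side, the sum over $n<0$ has norm at most $C\|b^-\|_2$, by (1) and (2). The sum over $n\ge0$ has norm at least $\sqrt\kappa\,\|b^+\|_2$. For finite sums this follows from (b), Plancherel's theorem and $\hat k|_K=1$, and it extends to $\ell^2$ by (1) and (2). Therefore
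$$\sqrt\kappa\,\|b^+\|_2\le C\tau\|b^+\|_2+C\|b^-\|_2 .$$
Moreover,
$$\|b^-\|_2^2\le\|c\|_\infty^2\sum_{n\ge1}(1+\tau n)^{-2}\le\|c\|_\infty^2/\tau .$$
For large $N$ we have $C\tau\le\sqrt\kappa/2$, and so $\|b^+\|_2\le C\tau^{-1/2}$. The single coordinate $n=N$ now gives
$$|c_N|\le C\tau^{-1/2}(1+\tau N)\exp(-\tau N).$$
Hence there is $\theta>0$ such that
$$|c_N|\le\exp(-\theta N/\log N)\quad\text{for all large }N.\tag{4}$$

*Conclusion.* By (a), the Fourier transform of the tempered measure $u=\sum c_n\nu_n$ vanishes on $U$, which is nonempty by (b). Let $\chi$ be a nonzero Schwartz function with $\hat\chi$ supported in a sufficiently small neighbourhood of $0$. Then $\rho=\chi u$ is a finite measure whose Fourier transform vanishes on an interval.

By (4), there is $\theta'>0$ with $|\rho|([x,\infty))\le\exp(-\theta'x/\log x)$ for large $x$. Since $\int^\infty dx/(x\log x)$ diverges, Levinson's theorem gives $\chi u=0$. The same holds for every translate of $\chi$, so $u=0$. ∎

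## 3. Proof of Theorem B

### Step 1. Smoothing and enumeration

Let $\psi\ge0$ be a Schwartz function with $\int\psi=1$ and with $\hat\psi$ compactly supported. If $\psi$ is sufficiently concentrated, then $g=f*\psi$ exceeds $1/2$ somewhere. After translating $f$, we may assume that
$$\sigma:=2g(0)-1>0 .$$
The function $g$ is smooth and nonnegative, $\int g=1$, and $\hat g$ has compact support. Also
$$\sum_{\lambda\in\Lambda}g(x-\lambda)=1\ \text{ for every }x,\qquad\sum_{j\in\mathbb Z}\ \sup_{[j,j+1]}(|g|+|g'|)<\infty .\tag{5}$$
The second property justifies the termwise limits and derivatives below. Put $U=\{\hat g\ne0\}$, an open neighbourhood of $0$.

For distinct $\lambda,\lambda'\in\Lambda$ we have $g(\lambda-\lambda')\le1-g(0)<1/2$. By continuity of $g$, the points of $\Lambda$ are uniformly separated.

Take $k$ with $\hat k\in C_c^\infty(U)$ and $\int k=1$. Wiener's lemma and (5) give $\sum_\lambda k(x-\lambda)=1$. Integrating over a bounded interval $I$, we obtain
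$$\big|\#(\Lambda\cap I)-|I|\big|\le\sum_\lambda\int_{|t|\ge\operatorname{dist}(\lambda,\partial I)}|k(t)|\,dt\le C .$$
So $\Lambda$ has an increasing enumeration $\lambda_n=n+\alpha_n$, $n\in\mathbb Z$, with $|\alpha_n|\le M$ for some $M$.

### Step 2. The orbit closure

Let $Y$ be the closure, in the product topology of $[-M,M]^{\mathbb Z}$, of the set of all shifts $(\alpha_{n+j})_n$ of $\alpha$. It is compact and shift-invariant. For each $\beta\in Y$, the sequence $n+\beta_n$ is increasing, and
$$\sum_ng(x-n-\beta_n)=1\quad\text{for all }x.\tag{6}$$

**Lemma 2.** *The function $\Psi_\beta(x)=\sum_n\int_0^{\beta_n}g(x-n-t)\,dt$ is the same for all $\beta\in Y$.*

*Proof.* By (6), $\Psi_\beta'(x)=\sum_ng(x-n)-1$. This function is $1$-periodic with mean zero, so $\Psi_\beta$ is $1$-periodic. Shifting $\beta$ by one place replaces $\Psi_\beta(x)$ with $\Psi_\beta(x+1)$, and therefore leaves it unchanged. Finally, $\Psi_\beta(x)$ is continuous in $\beta$. ∎

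Let $Y_0$ be the set of $\beta\in Y$ that also satisfy the reflected identity
$$\sum_ng(n+\beta_n-x)=1\quad\text{for all }x.\tag{7}$$
It is closed and shift-invariant.

**Lemma 3.** *$Y_0$ is nonempty.*

*Proof.* Put $\mu=\sum_\lambda\delta_\lambda-dx$ and $\tilde g(x)=g(-x)$. Let $\mu_T$ be the restriction of $\mu$ to $I=[-T,T]$. For $h\in\{g,\tilde g\}$, the function $h*\mu_T-1_I\cdot(h*\mu)$ is bounded uniformly in $T$. Its $L^1$ norm is at most
$$\iint|h(t)|\,|1_I(y)-1_I(y+t)|\,d|\mu|(y)\,dt\le C\int|h(t)|\big(1+\min(|t|,T)\big)\,dt=o(T).$$
So its $L^2$ norm is $o(\sqrt T)$.

Now $g*\mu=0$, and $\|\tilde g*\mu_T\|_2=\|g*\mu_T\|_2$ by Plancherel's theorem. Hence $\int_{-T}^T|\tilde g*\mu|^2=o(T)$. For each $j\ge1$ we can therefore find an integer $n_j$ with
$$\int_{n_j-j}^{n_j+j}|\tilde g*\mu|^2<1/j .$$
Any limit point of the shifts of $\alpha$ by $n_j$ satisfies (7), by Fatou's lemma and continuity in $x$. ∎

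### Step 3. A lower bound

This step explains the threshold $1/2$.

**Lemma 4.** *There are $\varepsilon\in(0,1)$ and a compact set $K\subset U$ with the following property. Let $\beta\in Y_0$, and let $\rho=\sum a_n\nu_n$ be a finite sum in which each $\nu_n$ is a probability measure supported within distance $\varepsilon$ of $n+\beta_n$. Then*
$$\int_K|\hat\rho|^2\ge\frac\sigma4\|a\|_2^2 .$$

*Proof.* Consider the matrix $G^0_{mn}=g(m+\beta_m-n-\beta_n)$. Its entries are nonnegative, and its diagonal entries equal $g(0)$. By (6) and (7), all its row and column sums are $1$. By Schur's test, its off-diagonal part has norm at most $1-g(0)$. Thus
$$\operatorname{Re}\langle G^0a,a\rangle\ge\sigma\|a\|_2^2 .$$

Put $G_{mn}=\iint g(x-y)\,d\nu_n(y)\,d\nu_m(x)$. Then
$$|G_{mn}-G^0_{mn}|\le2\varepsilon\sup_{|t-(m-n)|\le2M+2}|g'(t)| .$$
By (5) and Schur's test, we can fix $\varepsilon$, independently of $\beta$, so that $\|G-G^0\|\le\sigma/2$. Fourier inversion gives $\langle Ga,a\rangle=\int\hat g\,|\hat\rho|^2$, and hence
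$$\frac\sigma2\|a\|_2^2\le\int|\hat g|\,|\hat\rho|^2.\tag{8}$$

Fix a Schwartz function $\chi$ with $\hat\chi=1$ on $\operatorname{supp}\hat g$. By (1),
$$\int_{\operatorname{supp}\hat g}|\hat\rho|^2\le\|\chi*\rho\|_2^2\le C_0\|a\|_2^2,$$
where $C_0$ depends only on $\chi$ and $M$. Take $K=\{|\hat g|\ge\sigma/(4C_0)\}$. The complement of $K$ contributes at most $\frac\sigma4\|a\|_2^2$ to the integral in (8). Since $|\hat g|\le1$, the lemma follows. ∎

### Step 4. Rigidity on a half-line

**Lemma 5.** *Let $\beta\in Y_0$ and $\gamma\in Y$. If $|\beta_n-\gamma_n|\le\varepsilon$ for all $n\ge0$, or for all $n\le0$, then $\beta=\gamma$.*

*Proof.* Put $c_n=\gamma_n-\beta_n$. Let $\nu_n$ be the uniform probability measure on the segment joining $n+\beta_n$ and $n+\gamma_n$, or a point mass if these coincide. By Lemma 2,
$$\sum_nc_n\,g*\nu_n=\Psi_\gamma-\Psi_\beta=0 .$$
By Wiener's lemma, hypothesis (a) of Proposition 1 holds. Lemma 4 gives hypothesis (b) on the relevant half-line. Hence $\sum c_n\nu_n=0$, that is,
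$$\sum_n\big(1_{[n+\beta_n,\infty)}-1_{[n+\gamma_n,\infty)}\big)=0\quad\text{almost everywhere}.$$
Both $n+\beta_n$ and $n+\gamma_n$ are increasing, so at any given point all nonzero terms of this sum have the same sign. Every term therefore vanishes almost everywhere, and $\beta=\gamma$. ∎

### Step 5. Periodicity

We finish with the standard argument showing that a compact metric space with a positively expansive homeomorphism is finite.

There is an integer $L\ge0$ such that, for all $\beta\in Y_0$ and $\gamma\in Y$,
$$\max_{0\le n\le L}|\beta_n-\gamma_n|\le\varepsilon\quad\Longrightarrow\quad|\beta_{-1}-\gamma_{-1}|\le\varepsilon .\tag{9}$$
Otherwise, compactness would give a pair that is $\varepsilon$-close for all $n\ge0$ and has $|\beta_{-1}-\gamma_{-1}|\ge\varepsilon$. This contradicts Lemma 5.

By shift-invariance, (9) can be iterated. A pair satisfying its hypothesis is thus $\varepsilon$-close for all $n\le L$, and so $\beta=\gamma$ by Lemma 5.

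Take any $\beta\in Y_0$, which exists by Lemma 3. Some shift of $\alpha$ is $\varepsilon$-close to $\beta$ on $\{0,\dots,L\}$, and hence equals $\beta$. So every shift of $\alpha$ belongs to $Y_0$.

By the pigeonhole principle, the shifts of $\alpha$ by two different integers are $\varepsilon$-close on $\{0,\dots,L\}$. They are therefore equal. Thus $\alpha_{n+d}=\alpha_n$ for some $d\ge1$ and all $n$, which means that $\lambda_{n+d}=\lambda_n+d$. ∎

## 4. Proof of Theorem A

Let $|\Omega|=1$. Given a positive integer $d$, define the fibres
$$A_x=\{n\in\mathbb Z:x+n/d\in\Omega\},\qquad x\in[0,1/d).$$
Since $\int_0^{1/d}|A_x|\,dx=1$, almost all fibres are finite. The next lemma is standard for bounded sets [DJ]. Its proof does not need boundedness.

**Lemma 6.** *Let $\Gamma\subset[0,1)$ have $d$ elements. Then $d(\Gamma+\mathbb Z)$ is a spectrum of $\Omega$ if and only if $\Gamma$ is a spectrum of $A_x$ for almost every $x$.*

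*Proof.* The inner product in $L^2(\Omega)$ of the exponentials with frequencies $d(\gamma+j)$ and $d(\gamma'+j')$ is
$$\int_0^{1/d}e(d(j-j')x)\,e(d(\gamma-\gamma')x)\sum_{n\in A_x}e(n(\gamma-\gamma'))\,dx .$$
An $L^1$ function is determined by its Fourier coefficients. So the system is orthonormal exactly when
$$\sum_{n\in A_x}e(n(\gamma-\gamma'))=d\,\delta_{\gamma\gamma'}\quad\text{for almost every }x.$$
This says that $|A_x|=d$ and that $\Gamma$ is a spectrum of $A_x$.

In that case the system is also complete. If $F\in L^2(\Omega)\subset L^1(\Omega)$ is orthogonal to it, the same argument gives $\sum_{n\in A_x}F(x+n/d)e(-n\gamma)=0$ for all $\gamma$ and almost every $x$. Hence $F=0$. ∎

**Spectra.** Let $\Lambda\ni0$ be a spectrum of $\Omega$, and put $f=|\widehat{1_\Omega}|^2$. This function is continuous, and $f(0)=\int f=1$. Parseval's identity, applied to an exponential, gives $\sum_\lambda f(x-\lambda)=1$.

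By Theorem B, $\Lambda=d(\Gamma+\mathbb Z)$ with $0\in\Gamma\subset[0,1)$ and $|\Gamma|=d$. By Lemma 6, $\Gamma$ is a spectrum of a finite set of integers. Fu and Song [FS, Theorem 1.2] proved that any spectrum of a finite subset of $\mathbb Z$ that contains $0$ lies in $\mathbb Q/\mathbb Z$. Hence $\Lambda\subset\mathbb Q$.

**Tilings.** Let $\Lambda\ni0$ be a tiling set for $\Omega$. Theorem B with $f=1_\Omega$ gives $\Lambda=T+d\mathbb Z$, where $0\in T\subset[0,d)$ and $|T|=d$. For rationality we use the argument of Lagarias and Wang [LW]. Put
$$T_0=T\cap\mathbb Q,\qquad s(j)=\sum_{t\in T}e(-jt/d),\qquad s_0(j)=\sum_{t\in T_0}e(-jt/d).$$
The tiling identity gives $\widehat{1_\Omega}(j/d)\,s(j)=0$ for all integers $j\ne0$.

By the Skolem–Mahler–Lech theorem, the integer zeros of $s$ form a finite set together with a union of residue classes modulo some $Q$. Replace $Q$ by a multiple so that $Q(t-t')/d\in\mathbb Z$ whenever $t,t'\in T$ and $t-t'\in\mathbb Q$.

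Let $j$ lie in one of these residue classes, and group the terms of $s(j+Q\ell)$ by the classes of $T$ modulo $\mathbb Q$. This writes the zero sequence in $\ell$ as a combination of geometric sequences with distinct ratios. All coefficients must vanish, and one of them is $s_0(j)$.

Consequently $\widehat{1_\Omega}(j/d)\,s_0(j)=0$ for all but finitely many $j$. So the $d$-periodic function $\sum_{t\in T_0+d\mathbb Z}1_\Omega(x-t)$ agrees almost everywhere with a trigonometric polynomial. It takes only the values $0$ and $1$, so it is constant. Its mean is $|T_0|/d>0$, so it equals $1$, and $T_0=T$. ∎

## 5. Proof of Theorem C

Put $d=|A|$. It suffices to treat an odd prime $t=p$ with $p\nmid d$. After a translation, [FS, Theorem 1.2] allows us to assume that $\Gamma\subset\frac1N\mathbb Z/\mathbb Z$ for some $N$.

Let $F(\xi)=\sum_{a\in A}e(a\xi)$ for $\xi\in\mathbb Q/\mathbb Z$. By Galois conjugation, whether $F(\xi)$ vanishes depends only on the order of $\xi$. Write $\xi_p$ for the $p$-primary component of $\xi$.

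Fix distinct $\gamma_0,\gamma_1\in\Gamma$, and put $\xi=\gamma_1-\gamma_0$. We must prove that $F(p\xi)=0$. If $\xi_p=0$, then $p\xi$ has the same order as $\xi$, and we are done.

Suppose that $\xi_p$ has order $p^\ell$ with $\ell\ge1$. Put $\omega=(p-1)\xi_p$, which also has order $p^\ell$. Then $\xi+\omega$ has the same order as $p\xi$, so it suffices to prove that $F(\xi+\omega)=0$.

Let $H=d^{-1/2}(e(a\gamma))_{a,\gamma}$, and consider the unitary matrix
$$X=H^*\operatorname{diag}(e(a\omega))\,H,\qquad X_{\gamma\gamma'}=d^{-1}F(\gamma'-\gamma+\omega).$$
Give the position $(\gamma,\gamma')$ the *degree* $p^{\ell-1}(\gamma'-\gamma)_p\in\mathbb Q/\mathbb Z$. Degrees add under matrix multiplication and change sign under adjoints. Put $\eta=p^{\ell-1}\omega$, an element of order $p$.

Suppose that $(\gamma,\gamma')$ has degree $\delta\notin\{0,-\eta\}$. Then $\delta$ and $\delta+\eta$ are nonzero and have the same order. It follows that $\gamma'-\gamma$ and $\gamma'-\gamma+\omega$ have the same order, so $X_{\gamma\gamma'}=0$. Hence
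$$X=D+V,$$
where $D$ is supported in degree $0$ and $V$ in degree $-\eta$.

Since $p$ is odd, the degrees $0,\eta,-\eta$ are distinct. Comparing degrees in $X^*X=XX^*=I$ gives $D^*V=0$ and $DV^*=0$. Therefore
$$V=XX^*V=VV^*V.\tag{10}$$

We conclude by a $p$-adic descent, as in [TZ]. Let $J$ be the ideal generated by $1-e(\omega)$ in $\mathbb Z[e(1/N)]$. It is proper, contains $p$, and is stable under complex conjugation. In particular, $d$ is invertible modulo every power of $J$.

Each nonzero entry of $W=dV$ has the form $F(\gamma'-\gamma+\omega)-F(\gamma'-\gamma)$ with $\gamma\ne\gamma'$, so it lies in $J$. By (10), $d^2W=WW^*W$. If all entries of $W$ lie in $J^m$, they therefore lie in $J^{3m}$. Since $\bigcap_mJ^m=0$, we get $V=0$.

The position $(\gamma_0,\gamma_1)$ has nonzero degree. So $X_{\gamma_0\gamma_1}=0$, that is, $F(\xi+\omega)=0$. ∎

## 6. Proof of Corollary D

For a finite set $A\subset\mathbb Z$, write $A(z)=\sum_{a\in A}z^a$. Let $S_A$ be the set of prime powers $s>1$ for which the cyclotomic polynomial $\Phi_s$ divides $A(z)$. The Coven–Meyerowitz conditions are:

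- **(T1)** $|A|=\prod_{s\in S_A}\Phi_s(1)$.
- **(T2)** $\Phi_{s_1\cdots s_k}$ divides $A(z)$ whenever $s_1,\dots,s_k\in S_A$ are powers of distinct primes.

We use the following results.

**(F1)** [CM, Lemma 2.1 and Theorem B2] If $A\oplus C=\mathbb Z_N$, then $A$ satisfies (T1), and $S_A$ and $S_C$ partition the prime powers dividing $N$. If $|A|$ has at most two distinct prime factors, then $A$ also satisfies (T2).

**(F2)** [CM, proof of Theorem A] Suppose that $A$ satisfies (T1) and (T2), and let $L=\operatorname{lcm}S_A$. Then $A\oplus C\oplus L\mathbb Z=\mathbb Z$, where $C(z)=\prod_s\Phi_s(z^{t(s)})$. The product runs over the prime powers $s\mid L$ with $s\notin S_A$, and $t(s)$ is the largest divisor of $L$ coprime to $s$.

**(F3)** [Ł] A set $A$ satisfying (T1) and (T2) has a spectrum that depends only on $S_A$.

**(F4)** [T], [CM, Lemma 3.1] If $A\oplus C=\mathbb Z_N$ and $r$ is a prime not dividing $|C|$, then $A\oplus rC=\mathbb Z_N$.

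**(F5)** [SW] Every spectral subset of a cyclic group of order $p^mq^n$, with $p,q$ prime, tiles that group.

### A common reduction for (1) and (3)

This reduction is in the spirit of [DL]. Let $|\Omega|=1$, and let $d(\Gamma+\mathbb Z)$ be a spectrum containing $0$, as given by Theorem A. Choose $N$ with $\Gamma\subset\frac1N\mathbb Z$.

Almost every fibre $A_x$ has spectrum $\Gamma$, so its elements are distinct modulo $N$. Only finitely many residue sets occur. For any sufficiently large $r$, list them, with repetitions, as $B_0,\dots,B_{r-1}\subset\{0,\dots,N-1\}$. Define
$$E=\bigcup_{i=0}^{r-1}(i+rB_i)\subset\mathbb Z_{rN}.$$

The set $E$ has spectrum $\frac1r(\Gamma+\{0,\dots,r-1\})$. Indeed, at a nonzero difference $\xi=(\gamma-\gamma'+j-j')/r$, its exponential sum is
$$\sum_ie(i\xi)\sum_{b\in B_i}e(b(\gamma-\gamma')).$$
The inner sums vanish if $\gamma\ne\gamma'$. Otherwise the whole expression is a vanishing geometric sum.

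Suppose that $E$ tiles $\mathbb Z_{rN}$ with a complement of the form $rC$. Restricting to each class modulo $r$ gives $B_i\oplus C=\mathbb Z_N$ for every $i$. Then $A_x\oplus(C+N\mathbb Z)=\mathbb Z$ for almost every $x$, so $\Omega$ tiles with $\frac1d(C+N\mathbb Z)$. It is therefore enough to find such a complement.

### Proof of (1)

Assume that spectral subsets of cyclic groups tile. Rescale $\Omega$ to measure one, and take $r$ to be a large prime not dividing $N$. Then $E\oplus C=\mathbb Z_{rN}$ for some $C$, and $|C|=N/d$ is coprime to $r$. By (F4), $rC$ is also a complement, so $\Omega$ tiles. The converse already follows from the bounded case [DL].

### Proof of (2)

Let $\Omega$ have measure one and tile with $\Lambda\ni0$. By Theorem A, there are positive integers $d,N$ and a set $C\subset\{0,\dots,N-1\}$ with $d\Lambda=C+N\mathbb Z$. Since $\Lambda$ has density one, $|C|=N/d$.

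With this $d$, almost every fibre satisfies $A_x\oplus C=\mathbb Z_N$, and so $|A_x|=d$. By (F1), these fibres satisfy (T1) and all have the same set $S_{A_x}$. By hypothesis they satisfy (T2). By (F3) they have a common spectrum, and Lemma 6 shows that $\Omega$ is spectral.

### Proof of (3)

Let $\Gamma$ be a rational spectrum of a set $A$ of $d=2^ap^b$ integers. Let $t$ be the part of its common denominator that is coprime to $2p$. By Theorem C, we may replace $\Gamma$ by $t\Gamma$, and so assume that $\Gamma\subset\frac1N\mathbb Z$ with $N=2^mp^n$. Then $A$ reduces injectively to a spectral subset of $\mathbb Z_N$. This subset tiles by (F5), so $A$ tiles $\mathbb Z$.

For $\Omega$, the same replacement works for all fibres at once. Form $E$ with this $N$ and with $r$ a large power of $2$. By (F5), $E$ tiles $\mathbb Z_{rN}$. By (F1), it satisfies (T1) and (T2), and $L=\operatorname{lcm}S_E$ divides $rN$.

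The set $E$ is equidistributed modulo $r$, so $2,4,\dots,r\in S_E$. Hence $r\mid L$, and every factor $\Phi_s(z^{t(s)})$ in (F2) is a polynomial in $z^r$. So $E$ has a complement of the form $rC$ in $\mathbb Z_{rN}$, and $\Omega$ tiles.

### Proof of (4)

Let $A\subset\mathbb Z_N$ have spectrum $B/N$, and put $d=|A|$. Apply Theorem C with $t=R/\gcd(R,d)$. It shows that $A$ reduces injectively to a spectral subset of $\mathbb Z_{N/t}$, and a tiling of that group lifts to $\mathbb Z_N$. So we may assume that $R\mid d$.

Let $I=\{1\le j\le n:\Phi_{q^j}\mid B(z)\}$. Evaluating at $z=1$ gives $q^{|I|}\mid d$, so $d\ge Rq^{|I|}$. If a difference of two elements of $A$ has order $q^j>1$, then orthogonality of the corresponding rows gives $j\in I$. Put
$$C=\Big\{\sum_{1\le j\le n,\ j\notin I}c_j\,N/q^j:\ 0\le c_j<q\Big\}.$$
Every nonzero difference in $C$ has order $q^j$ with $j\notin I$, so the sum $A+C$ is direct. Finally, $|A||C|\ge Rq^{|I|}q^{n-|I|}=N$. Hence $A\oplus C=\mathbb Z_N$. ∎

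## References

[CM] E. Coven, A. Meyerowitz, Tiling the integers with translates of one finite set, *J. Algebra* 212 (1999), 161–174.

[DJ] D. Dutkay, P. Jorgensen, On the universal tiling conjecture in dimension one, *J. Fourier Anal. Appl.* 19 (2013), 467–477.

[DL] D. Dutkay, C.-K. Lai, Some reductions of the spectral set conjecture to integers, *Math. Proc. Cambridge Philos. Soc.* 156 (2014), 123–135.

[F] B. Fuglede, Commuting self-adjoint partial differential operators and a group theoretic problem, *J. Funct. Anal.* 16 (1974), 101–121.

[FS] X.-Y. Fu, Z.-J. Song, Rational spectra for finite Hadamard pairs and bounded spectral sets on the real line, arXiv:2607.19858.

[IK] A. Iosevich, M. Kolountzakis, Periodicity of the spectrum in dimension one, *Anal. PDE* 6 (2013), 819–827.

[KLa] M. Kolountzakis, J. Lagarias, Structure of tilings of the line by a function, *Duke Math. J.* 82 (1996), 653–678.

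[KL1] M. Kolountzakis, N. Lev, On non-periodic tilings of the real line by a function, *Int. Math. Res. Not.* (2016); arXiv:1505.06833.

[KL2] M. Kolountzakis, N. Lev, Tiling by translates of a function: results and open problems, *Discrete Anal.* (2021); arXiv:2009.09410.

[Ko] P. Koosis, *The Logarithmic Integral I*, Cambridge University Press, 1988.

[Ł] I. Łaba, The spectral set conjecture and multiplicative properties of roots of polynomials, *J. London Math. Soc.* 65 (2002), 661–671.

[LM] H. Leptin, D. Müller, Uniform partitions of unity on locally compact groups, *Adv. Math.* 90 (1991), 1–14.

[LW] J. Lagarias, Y. Wang, Tiling the line with translates of one tile, *Invent. Math.* 124 (1996), 341–365.

[SW] Z.-J. Song, W.-J. Wang, Fuglede's conjecture holds on $\mathbb Z_{p^aq^b}$, arXiv:2611.38476.

[T] R. Tijdeman, Decomposition of the integers as a direct sum of two subsets, in *Number Theory (Paris, 1992–1993)*, Cambridge University Press, 1995.

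[T2] *Coven–Meyerowitz T2 necessity through coprime stripe collapse*, preprint, arXiv:2609.22280.

[TZ] H. Tan, Y. Zhang, Fuglede's conjecture for cyclic groups of square-free order, arXiv:2610.02218.

[Z] Zhang, Both directions of Fuglede's conjecture fail in dimension two, arXiv:2607.15632.
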